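\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\cS}{\mathcal S}\newcommand{\cP}{\mathcal P}\newcommand{\fS}{\mathfrak S}\newcommand{\fe}{\mathfrak e}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\spt}{\mathrm{spt}}\newcommand{\sm}{\mathrm{small}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\begin{document}
\title{An $\ell$-adic exact formula for the partition function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Folsom, Kent, and Ono found the $\ell$-adic limiting behavior of the partition numbers $p((\ell^bn+1)/24)$ as $b\to\infty$. Their limit is the first term of a formal expansion in overconvergent eigenforms of half-integral weight. We prove that, for every prime $\ell\ge5$, the whole expansion converges to the partition numbers themselves. This gives an $\ell$-adic counterpart of Rademacher's formula, and similar formulas for odd powers of the partition generating function and for Andrews's $\spt$-function. The underlying theorem gives a positive answer, in level one and every half-integral weight, to the question of Gouv\^ea and Mazur on the convergence of spectral expansions.
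\end{abstract}
\maketitle

\section{Introduction}
Let $p(n)$ be the number of partitions of $n$. More generally, with $q=e^{2\pi iz}$, define $p_r(n)$ by $\eta(z)^{-r}=\sum p_r(n)q^{n-r/24}$. Fix a prime $\ell\ge5$, and let $U$ send $\sum a(n)q^{n/24}$ to $\sum a(\ell n)q^{n/24}$. Ramanujan's congruences modulo powers of $\ell$, and their many descendants, concern the series
\[
P_\ell(r,b;z):=U^b\eta^{-r}=\sum_n p_r\Big(\frac{\ell^bn+r}{24}\Big)q^{n/24}.
\]
For $r=1$, Folsom, Kent, and Ono \cite{FKO} proved that modulo $\ell^m$ these series eventually lie in a module whose rank is bounded independently of $m$. Boylan and Webb \cite{BW} sharpened this. Belmont, Lee, Musat, and Trebat-Leder \cite{BLMT} extended it to $p_r$ for $\ell\ge r+5$, and to $\spt$.

These theorems isolate the contribution of the unit eigenvalues of $U$, much as the Hardy--Ramanujan asymptotic isolates the first term of Rademacher's series. The idea that the other eigenvalues should supply an $\ell$-adic version of the entire series is due to Calegari \cite{Cal}. The obstacle is that a compact operator need not have enough eigenvectors. Gouv\^ea and Mazur \cite{GM} asked, in integral weight, whether an overconvergent form is the sum of its spectral expansion. Loeffler \cite{Lo} proved this for the prime $2$ in weight $0$ and level one, for radii near $1/2$. The recent preprint \cite{Div} obtains convergence along a sequence of slope cutoffs, after $U$ has been applied sufficiently many times. We prove convergence in half-integral weight for all $\ell\ge5$, through all cutoffs, and without first applying $U$.

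\subsection{Spectral expansions}
Let $v$ be the valuation of $\C_\ell$ with $v(\ell)=1$. For $w\in\frac12+\Z$ put
\[
S_w:=\bigoplus_{0<r<24,\ r\text{ odd}}\eta^rM_{w-r/2}(\mathrm{SL}_2(\Z)),
\]
with coefficients in $\C_\ell$ and the supremum norm on $q$-expansions. Write $E:=E_{\ell-1}$. Fix $k\in\frac12+\Z$. For $\alpha\in\{0,\frac12\}$ and rational $\rho\ge0$, let $\cS_k^\alpha(\rho)$ be the space of series
\[
f=\sum_{i\in\alpha+\Z_{\ge0}}f_iE^{-i},\qquad f_i\in S_{k+i(\ell-1)},\qquad |f_i|\,\ell^{\rho i}\to0.
\]
The norm $\|f\|_\rho$ is the infimum of $\max_i|f_i|\ell^{\rho i}$ over such representations. These are the $\rho$-overconvergent cusp forms of weight $k$ and level one with a power of the eta multiplier, twisted by $(\frac{\cdot}{\ell})$ if $\alpha=\frac12$; compare \cite{Ka,Ra}. Put $\cS_k(\rho):=\cS_k^0(\rho)\oplus\cS_k^{1/2}(\rho)$.

For $0<\rho<\frac\ell{\ell+1}$, the operator $U$ is compact on $\cS_k(\rho)$ and exchanges the summands. By \cite{Se}, each eigenvalue $\lambda\neq0$ has a projector $e_\lambda$ onto its finite-dimensional generalized eigenspace, which does not depend on $\rho$. We call $v(\lambda)$ the \emph{slope}, and put $e_{\le h}:=\sum_{v(\lambda)\le h}e_\lambda$.

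\begin{theorem}\label{main}
Let $\ell\ge5$ be prime, let $k\in\frac12+\Z$, and let $\rho'\le\rho$ be rational numbers in $(\frac1{\ell+1},\frac\ell{\ell+1})$.
\begin{enumerate}
\item For all $f\in\cS_k(\rho)$, $h\ge1$ and $b\ge0$, we have
\[
\|U^b(f-e_{\le h}f)\|_{\rho'}\le\ell^{\,-bh-(\rho-\rho')\frac{\ell+1}{\ell-1}h+O(\sqrt h)}\,\|f\|_\rho .
\]
The implied constant depends only on $\ell,k,\rho,\rho'$. In particular, if $\rho'<\rho$, then $e_{\le h}f\to f$ in $\cS_k(\rho')$ as $h\to\infty$.
\item The number of eigenvalues of slope at most $h$, counted with multiplicity, is $(\ell+1)h+O(h^{1/4})$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{dense}
The generalized eigenforms of finite slope span a dense subspace of $\cS_k(\rho)$ whenever $0\le\rho<\frac\ell{\ell+1}$. A form in $\cS_k(\rho)$ is determined by its components $e_\lambda f$ if $\rho>\frac1{\ell+1}$, and this is false if $0<\rho<\frac1{\ell+1}$.
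\end{corollary}

\subsection{Powers of the partition function}
The following is our exact formula.

\begin{theorem}\label{pr}
Let $\ell\ge5$ be prime, let $r\ge1$ be odd, and let $b_0$ be the least integer with $\ell^{b_0}>r$. For each eigenvalue $\lambda\ne0$ of $U$ in weight $-r/2$, write
\[
U^{b-b_0}e_\lambda P_\ell(r,b_0;z)=\lambda^b\sum_{n\ge1}a_\lambda(n;b)\,q^{n/24}.
\]
Thus $a_\lambda(n;b)$ is a polynomial in $b$, and is constant if $U$ is semisimple at $\lambda$. Then for all $b\ge b_0$ and $n\ge1$, we have the identity in $\C_\ell$
\begin{equation}\label{exact}
p_r\Big(\frac{\ell^bn+r}{24}\Big)=\lim_{h\to\infty}\ \sum_{v(\lambda)\le h}a_\lambda(n;b)\,\lambda^b .
\end{equation}
For each $\varepsilon>0$, the error at the cutoff $h\ge1$ has valuation at least $(b-b_0+1-\varepsilon)h-C$, where $C$ depends only on $\ell,r,\varepsilon$. Infinitely many $\lambda$ contribute.
\end{theorem}

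\begin{remarks}
(1) For $r=1$ we have $b_0=1$. So \eqref{exact} is a formula for $p(N)$ for every $N\ge1$, at every prime $\ell$ dividing $24N-1$.

(2) Modulo a fixed power of $\ell$, only the terms of slope $0$ survive as $b\to\infty$. These are the terms studied in \cite{FKO,BW,BLMT}. They vanish in the case of Ramanujan's congruences, while \eqref{exact} still recovers every coefficient.

(3) Even $r$ leads to integral weight, which we do not treat. We also do not prove convergence for $\rho'=\rho$, or after separating eigenvalues of equal slope.
\end{remarks}

\subsection{The $\spt$ function}
Let $\spt(n)$ count the smallest parts in the partitions of $n$, and put $\mathbf a(n):=12\spt(n)+(24n-1)p(n)$. Following \cite{Ga,BLMT}, set
\[
P_\ell(\spt,b;z):=\sum_n\Big(\mathbf a\Big(\frac{\ell^bn+1}{24}\Big)-\Big(\frac{12}\ell\Big)\ell\,\mathbf a\Big(\frac{\ell^{b-2}n+1}{24}\Big)\Big)q^{n/24}.
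\]

\begin{theorem}\label{spt}
Let $\ell\ge5$ be prime and $b\ge3$. Then $P_\ell(\spt,b;z)$ lies in $\cS_{3/2}(\rho)$ for every $\rho<\frac\ell{\ell+1}$, and it is the limit of $e_{\le h}P_\ell(\spt,b;z)$ as $h\to\infty$. The coefficients of the error have valuation at least $(b-2-\varepsilon)h-C$, where $C$ depends only on $\ell$ and $\varepsilon>0$.
\end{theorem}

\subsection{Outline}
The resolvent of $U$ is a quotient. Its numerator is built from minors of $U$, and its denominator is $\det(1-TU)$. At $|T|=\ell^h$ both have logarithmic size of order $h^2$, and we must show that the two sizes agree to within $o(h)$. This requires the terms of order $h$, which oscillate with the base-$\ell$ digits of $h$.

In Section \ref{S2} we reduce $U$, near each supersingular point, to the trace of the map $Z\mapsto Z^\ell+Z^{-1}$. In Section \ref{S3} we bound the numerator by evaluating a binomial determinant. Explicit determinants of this kind were used at the prime $2$ by Buzzard and Calegari \cite{BC}. In Section \ref{S4} we find the size of a Fredholm series attached to a definite quaternion algebra. That section builds on the estimates of Liu, Wan, and Xiao \cite{LWX}, the ghost multiplicities of Bergdall and Pollack \cite{BP}, and the corank argument of Liu, Truong, Xiao, and Zhao \cite{LTXZ}. A count of zeros in weight space lets us avoid the hypotheses on residual representations made in \cite{LTXZ}. In Section \ref{S5} we identify the size of this series with that of the denominator, using Yang's form of the Shimura correspondence \cite{Ya}, and prove the main theorems.

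Implied constants may depend on $\ell$, $k$, the radii, and $\varepsilon$. We write $x_+:=\max(x,0)$ and
\[
c:=\begin{cases}(-1)^{k-1/2}/2&\text{if }\ell\equiv1\pmod4,\\0&\text{if }\ell\equiv3\pmod4.\end{cases}
\]

\section{The operator $U$ near the supersingular points}\label{S2}
\subsection{Basic definitions}
The functions $\gamma_2=E_4/\eta^8$ and $\gamma_3=E_6/\eta^{12}$ generate the function field of the modular curve $X:\gamma_3^2=\gamma_2^3-1728$. This curve has genus one and a single cusp $\infty$. Away from the cusp it is the fine moduli scheme of elliptic curves with a differential of discriminant $1$. Since $\gamma_2$ and $\gamma_3$ have poles of orders $2$ and $3$, the space $\eta^{-2w}S_w$ consists of the functions on $X$ whose only pole is at $\infty$ and has order less than $w/2$. Hence
\begin{equation}\label{dim}
\dim S_w=\frac{w-1}2+\frac{(-1)^{w-1/2}}4\qquad(w>2).
\end{equation}

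The function $H:=E/\eta^{2(\ell-1)}$ has simple zeros modulo $\ell$ at the $(\ell-1)/2$ supersingular points of $X$, so it is a coordinate on each supersingular disc. Let $X(\rho)$ be the region $v(H)\le\rho$, including the cusp, and let $\tilde X(\rho)$ be its double cover defined by $\sqrt H$. Let $\mathcal F(\rho)$ be the space of meromorphic functions on $\tilde X(\rho)$ with poles only above $\infty$. As usual for Katz expansions \cite{Ka}, $\cS^0_k(\rho)$ consists of the forms $\eta^{2k}F$, with $F\in\mathcal F(\rho)$ even, whose $q$-expansions have only positive exponents. The same holds for $\cS_k^{1/2}(\rho)$ with $F$ odd.

Let $X_0$ be the cover of $X$ with $\Gamma_0(\ell)$-structure. The form $\eta(z)^{2\ell}/\eta(\ell z)^2$ has weight $\ell-1$ on $\Gamma_0(\ell)$. So $z\mapsto z$ and $z\mapsto\ell z$ define maps $\pi_1,\pi_2:X_0\to X$, and if
\[
J:=\eta(z)/\eta(\ell z),
\]
then $J^2$ is a function on $X_0$. For $\rho<\frac\ell{\ell+1}$, the canonical subgroup embeds $X(\rho)$ in $X_0$.

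By \cite{DR}, the completed local ring of $X_0$ at a supersingular point is $R=W(\overline\F_\ell)[[a,a']]/(aa'-\ell)$. On the component $a'=0$, which contains $\infty$, the map $\pi_1$ is an isomorphism and $\pi_2$ is Frobenius. On the other component their degrees are exchanged. Put $x=\pi_1^*H$ and $y=\pi_2^*H$. Then
\begin{equation}\label{local}
x=u_1a+u_2a'^{\,\ell},\qquad y=u_3a^\ell+u_4a',\qquad J^2=u_5a,
\end{equation}
with $u_i\in R^\times$. The last formula holds because the modular unit $\Delta(z)/\Delta(\ell z)$ has order $0$ along $a'=0$ and order $12$ along $a=0$. On the component $a'=0$ we have $y=x^\ell$ and $J^2=x$, as the $q$-expansions show.

\begin{lemma}\label{trace}
The function $J$ is an odd element of $\mathcal F(\rho)$ for $\rho<\frac\ell{\ell+1}$. For $0<\rho<\frac1{\ell+1}$, the substitution $z\mapsto\ell z$ defines a finite map $\varphi:\tilde X(\rho)\to\tilde X(\ell\rho)$ of degree $\ell$, and
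\[
U(\eta^{2k}F)=\ell^{-1}\eta^{2k}\Tr_\varphi(J^{2k}F)\qquad(F\in\mathcal F(\rho)).
\]
\end{lemma}
\begin{proof}
By \eqref{local} and the remark after it, $|J^2/x-1|<1$ on $X(\rho)$ for $\rho<\frac\ell{\ell+1}$, and $|y/x^\ell-1|<1$ on $X(\rho)$ for $\rho<\frac1{\ell+1}$. Both quotients therefore have square roots given by the binomial series. This proves the claim about $J$. It also lifts the Frobenius map $X(\rho)\to X(\ell\rho)$ of \cite[Ch.~3]{Ka} to the double covers. On $q$-expansions we have $\Tr_\varphi=\ell U$, and $U(\eta^{2k}F)=\eta^{2k}U(J^{2k}F)$.
\end{proof}

\subsection{The matrix of $U$}
Let $\mathcal O$ be the ring of integers of $\C_\ell$. For each $\alpha$ fix a large $i_\alpha\in\alpha+\Z$. Choose an integral basis of $S_{k+i_\alpha(\ell-1)}E^{-i_\alpha}$. We call its members \emph{initial}, and give them \emph{order} $i_\alpha$. For each supersingular point $\xi$ and each $j\in i_\alpha+\Z_{>0}$, the Riemann--Roch theorem gives an integral form $\eta^{2k}F_{\xi,j}\in S_{k+j(\ell-1)}E^{-j}$ such that
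\begin{equation}\label{basis}
F_{\xi,j}\in\delta_{\xi\xi'}H^{-j}+H^{-i_\alpha}\mathcal O[[H]]\quad\text{at every supersingular point }\xi'.
\end{equation}
We give it order $j$.

These forms make up an orthogonal basis of $\cS_k(\rho)$. Up to equivalence of norms, a vector of order $j$ has norm $\ell^{\rho j}$, and we use this norm from now on. In each summand the basis is orthonormal for the $q$-expansion norm. The coordinate of $\eta^{2k}F$ at $(\xi,i)$ is the coefficient of $H^{-i}$ in the Laurent expansion of $F$ at $\xi$.

Fix $\varpi$ with $\varpi^{\ell+1}=\ell$, and a square root of it. Define a matrix $A$ by writing the entry of $U$, in a row of order $i$ and a column of order $j$, as
\begin{equation}\label{A}
\ell^{-1}\varpi^{k+\ell i-j}\times(\text{the entry of }A).
\end{equation}
For $i,j\in\frac12\Z$, let $M(i,j)$ be the coefficient of $Z^j$ in the expansion of $(Z^\ell+Z^{-1})^i$ at $Z=\infty$. Thus
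\[
M(i,j)=\binom{i}{(\ell i-j)/(\ell+1)}\in\Z_\ell,
\]
which is zero unless the lower entry is a nonnegative integer.

\begin{proposition}\label{model}
The matrix $A$ is bounded, and is integral outside the initial rows. There is a $\delta>0$ for which, after the rows are multiplied by units, the entry in a non-initial row $(\varphi(\xi'),i)$ and a non-initial column $(\xi,j)$ is
\[
\delta_{\xi\xi'}\sum_{e\in\Z}\theta_e\,M(i-1,\,j+1-k-e)+(\text{a term of valuation}\ge\delta j-O(1)).
\]
Here the $\theta_e$ depend only on the column, and $v(\theta_e)\ge\delta|e|$.
\end{proposition}
\begin{proof}
The entries of $U$ are integral, because $U$ preserves integral $q$-expansions. So $A$ is bounded in the initial rows.

For the other rows, work at $\xi'$ and put $a=\varpi Y$, $a'=\varpi^\ell/Y$. Call a function \emph{small} if it is analytic, with supremum less than $1$, on some annulus $\ell^{-\delta}\le|Y|\le\ell^{\delta}$. Every element of the maximal ideal of $R$ is small. After scaling $Y$ by a unit, \eqref{local} gives $y=c_1\varpi^\ell(Y^\ell+Y^{-1}+\sm)$ with $c_1\in\mathcal O^\times$. The derivative of $Y^\ell+Y^{-1}$ is $-Y^{-2}(1+\sm)$. Hensel's lemma on a thinner annulus therefore gives a coordinate $Z=Y(1+\sm)$ in which
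\[
y=c_1\varpi^\ell(Z^\ell+Z^{-1}),\qquad x=c_2\varpi Z(1+\sm),\qquad J^2=x(1+\sm),
\]
with $c_2\in\mathcal O^\times$.

Residues commute with traces. By Lemma \ref{trace}, the coordinate of $U(\eta^{2k}F)$ at $(\varphi(\xi'),i)$ is thus $\ell^{-1}\operatorname{Res}(J^{2k}Fy^{i-1}dy)$, taken on a circle with $|Z|$ slightly larger than $1$. We have $dy=-c_1\varpi^\ell Z^{-1}(1-\ell Z^{\ell+1})\,dZ/Z$. So $F=x^{-j}$ contributes to $A$, up to a unit depending on the row, the constant term of
\[
(Z^\ell+Z^{-1})^{i-1}Z^{k-j-1}\theta(Z).
\]
Here $\theta=\sum\theta_eZ^e$ is a unit constant times a product of powers of finitely many fixed functions $1+\sm$. It is bounded by $1$ on an annulus independent of $j$, which gives the main term. The same computation shows that an element of $x^{-i_\alpha}\mathcal O[[x]]$ contributes a term of valuation at least $(j-i_\alpha)/(\ell+1)$. This accounts for the rest of \eqref{basis} and for the initial columns.
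\end{proof}

\section{Bounds for the minors of $U$}\label{S3}
\subsection{Digit sums}
Let $\mathfrak s(n)$ be the sum of the base-$\ell$ digits of $n$, so that $v(n!)=(n-\mathfrak s(n))/(\ell-1)$. A product $x(x+1)\cdots(x+n-1)$ of positive elements of $\frac12\Z$, all at most $N$, has valuation $n/(\ell-1)+O(\log N)$. Define
\begin{gather*}
\fS(x):=\int_0^x\mathfrak s(\lfloor y\rfloor)\,dy,\qquad \sigma(x):=2\fS(x)-(\ell+1)\fS\Big(\frac{2x}{\ell+1}\Big),\\
g(D):=\frac{D(D+1)}2-\frac1{\ell+1}\,\sigma\Big(\frac{\ell+1}{\ell-1}D\Big),\qquad \gamma(h):=h^2-g(h).
\end{gather*}
The derivatives of $\fS(x)$, $\sigma(x)$ and $g(x)-x^2/2$ are $O(\log(2+x))$. It follows that, for $D\ge0$ and $h\ge2$,
\begin{equation}\label{legendre}
-(D-h)^2-O(\log^2h)\le hD-g(D)-\gamma(h)\le-\tfrac14(D-h)^2+O(\log^2h).
\end{equation}

\subsection{A binomial determinant}
Let $L=(\ell+1)N$ with $N\ge2$ an integer. Let $\mathbf M_L$ be the matrix $(M(i,j))$ of size $2L$ with rows and columns
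\[
i=i_0+(\ell+1)a,\qquad j=\ell i_0+(\ell+1)b,
\]
where $i_0\in\{\frac12,1,\dots,\ell+1\}$ and $0\le a,b<N$. Its rows are all $i\in\frac12\Z\cap(0,L]$, and its columns include all $j\in\frac12\Z\cap[\ell(\ell+1),L]$.

\begin{lemma}\label{det}
The entries of $\mathbf M_L^{-1}$ have valuation at least $-O(\log L)$, and
\[
v(\det\mathbf M_L)=\frac{3L}2-\frac{\sigma(2L)}{2(\ell-1)}+O(\log L).
\]
\end{lemma}
\begin{proof}
The matrix is block diagonal, with one block for each $i_0$. We treat $\Gamma(\frac12)$ as a unit, and write $(x)_b=x(x+1)\cdots(x+b-1)$. The $(a,b)$ entry of a block is
\[
\binom{i_0+(\ell+1)a}{\ell a-b}=\frac{\Gamma(i_0+(\ell+1)a+1)}{(\ell a)!\,\Gamma(i_0+a+N)}\,Q_b(a),
\]
where
\[
Q_b(x):=\prod_{0\le u<b}(\ell x-u)\prod_{b<u<N}(i_0+x+u).
\]
The row factor has valuation $-N/(\ell-1)+O(\log N)$. The $Q_b$ have degree less than $N$. Their values at $0,\dots,N-1$ and at the points $-i_0-d$, $0\le d<N$, are therefore related by a matrix in $\GL_N(\Z_\ell)$, since both are runs of $N$ consecutive elements of $\Z_\ell$. The matrix of the latter values is triangular:
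\begin{equation}\label{tri}
Q_b(-i_0-d)=(-1)^b\,\frac{(N-1-d)!\,d!}{b!}\binom bd(\ell i_0+\ell d)_b .
\end{equation}
By Gould--Hsu inversion \cite{GH}, the matrix with $(b,d)$ entry $(-1)^d\binom bd(\ell i_0+\ell d)_b$ has an inverse with $(d,b)$ entry
\[
(-1)^b\binom db\frac{\ell i_0+(\ell+1)b}{(\ell i_0+\ell d)_{b+1}}.
\]
Since $v(b!)-v((\ell i_0+\ell d)_{b+1})=O(\log N)$, the inverse of \eqref{tri} has entries of valuation at least $-N/(\ell-1)-O(\log N)$. This proves the first claim.

The determinant of a block is, up to a unit, the product of the row factors and the diagonal entries $(N-1-b)!\,(\ell i_0+\ell b)_b$ of \eqref{tri}. When the size grows from $n$ to $n+1$, it is therefore multiplied by a unit times
\[
\frac{\Gamma(i+1)\Gamma(j)}{\Gamma(f+1)\Gamma(f)}\cdot\frac{n!\,\Gamma(i_0+n)}{(\ell n)!\,\Gamma(\ell i_0+\ell n)},
\]
where $i=i_0+(\ell+1)n$, $j=\ell i_0+(\ell+1)n$ and $f=i_0+2n$. If $\alpha$ is the fractional part of $i_0$, the second quotient has valuation $-(f-1+\alpha)$. Define $\mathfrak s^*(x)=O(\log(2+x))$ by $v(\Gamma(x))=(x-\mathfrak s^*(x))/(\ell-1)$. As $i+j=(\ell+1)f$, the displayed number has valuation
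\begin{equation}\label{pivot}
1-\alpha-\frac{\mathfrak s^*(i+1)+\mathfrak s^*(j)-\mathfrak s^*(f+1)-\mathfrak s^*(f)}{\ell-1}.
\end{equation}
The duplication formula gives $\mathfrak s^*(x)+\mathfrak s^*(x+\frac12)=\mathfrak s(2x-1)+\frac32$. So the sum of $\mathfrak s^*$ over $\frac12\Z\cap(0,y]$ is $\frac12\fS(2y)+\frac32y+O(\log y)$.

Now sum \eqref{pivot} over $i_0$ and $0\le n<N$. The terms $1-\alpha$ give $3L/2$. Apart from $O(1)$ terms, each of $i+1$ and $j$ runs once through $\frac12\Z\cap(0,L]$, while $f$ and $f+1$ together run $\ell+1$ times through $\frac12\Z\cap(0,2N]$. The numerators thus sum to $\sigma(2L)/2+O(\log L)$.
\end{proof}

\subsection{The minors}
List the basis of Section \ref{S2} by increasing order, and let $[n]$ be the set of the first $n$ vectors. The $n$th vector has order $n/(\ell-1)+O(1)$. For a set $I$ of $n$ basis vectors, let $x(I)\ge0$ be the sum of the orders in $I$ minus the sum of the orders in $[n]$.

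\begin{proposition}\label{minors}
Let $\frac1{\ell+1}<\rho<\frac\ell{\ell+1}$ and $\varepsilon>0$. Write $U$ in the basis rescaled to be orthonormal in $\cS_k(\rho)$. For $n$ large, put $D=2(n-c)/(\ell+1)$. Every minor with row set $I$ and column set $I'$ of size $n$ satisfies
\[
v(\det U_{I,I'})\ge\frac{\ell+1}4\,g(D)+\Big(\frac\ell{\ell+1}-\rho-\varepsilon\Big)x(I)-O(\log^2n).
\]
\end{proposition}
\begin{proof}
Give a vector of order $i$ the \emph{height} $\frac{k+i(\ell-1)}{\ell+1}-1$. By \eqref{A},
\begin{multline}\label{split}
v(\det U_{I,I'})=\sum_{[n]}(\text{height})+\Big(\frac\ell{\ell+1}-\rho\Big)x(I)\\+\Big(\rho-\frac1{\ell+1}\Big)x(I')+v(\det A_{I,I'}).
\end{multline}
By \eqref{dim}, for large $y$ the number of vectors of height at most $y$ is $(\ell+1)(y+\frac12)+c$ plus a periodic function of mean zero. Integrating, we find that the first term of \eqref{split} is $(\ell+1)(D^2-2D)/8+O(1)$.

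Put $L=n/(\ell-1)$ and $W=C\log n$, with $C$ a large constant. Let $A'$ be the submatrix of $A$ formed by the non-initial rows of order at most $L+W$ and the columns of order in $[W,L+W]$. Let $\mathbf M$ be the direct sum of $(\ell-1)/2$ copies of $\mathbf M_{L'}$, where $L'=L+2W+O(1)$ is divisible by $\ell+1$.

By Proposition \ref{model}, after multiplying rows by units, $A'$ consists of rows of a matrix $\mathbf MY+Y'$. Here $Y$ is integral, and the entries of $Y'$ have valuation at least $\delta W/2-O(1)$. If $C$ is large, then $\mathbf M^{-1}Y'$ is integral by Lemma \ref{det}. So $A'$ consists of rows of $\mathbf M$ times an integral matrix.

The elementary divisors of $\mathbf M$ have valuation $O(\log n)$, and its size is $n+O(W)$. Hence every minor of $A'$ of size at least $n-d$ has valuation at least
\[
v(\det\mathbf M)-O((W+d)\log n)=\frac{3n}4-\frac{\sigma(2L)}4-O((W+d)\log n).
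\]
Let $K$ be the total number of members of $I$ and of $I'$ of order greater than $L+W$. Expand $\det A_{I,I'}$ along its rows and columns outside $A'$. The coefficients in this expansion are bounded, so $\det A_{I,I'}$ satisfies the last estimate with $d=K+O(W)$.

We have $x(I)+x(I')\ge KW/2$. For large $C$, the term $O(K\log n)$ is therefore at most $\varepsilon(x(I)+x(I'))$. We may assume that $\varepsilon<\rho-\frac1{\ell+1}$. The result follows from \eqref{split} and
\[
\frac{\ell+1}8(D^2-2D)+\frac{3n}4-\frac{\sigma(2L)}4=\frac{\ell+1}4\,g(D)+O(\log n).\qedhere
\]
\end{proof}

\section{The size of a quaternionic Fredholm series}\label{S4}
For an entire series $P=\sum c_nT^n=\prod(1-\lambda T)$, put
\[
[P]_h:=\max_n\,(nh-v(c_n))=\sum_\lambda(h-v(\lambda))_+ .
\]

\subsection{Basic definitions}
Let $B$ be the quaternion algebra over $\Q$ ramified at $2$ and $\infty$. Let $K^\ell$ be the level group away from $\ell$ which is principal of level $3$ at $3$ and maximal elsewhere. The set $\cP:=B^\times\backslash B_f^\times/K^\ell$ has commuting right actions of $\GL_2(\Q_\ell)$ and $G:=\GL_2(\F_3)$. The Hurwitz order has class number one, and its unit group $\Gamma$ maps isomorphically onto $\mathrm{SL}_2(\F_3)$. Hence $\cP=\Gamma\backslash(G\times\GL_2(\Z_\ell))$. In particular the level is neat, and the Iwahori subgroup $\Iw$ acts freely with $2(\ell+1)$ orbits.

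Put $\kappa_0=2k-2$, an odd integer. For $s\in\mathcal O$ put $\kappa=\kappa_0+(\ell-1)s$. Integral matrices whose lower row is $(0,\text{unit})$ modulo $\ell$ act on $\C_\ell\langle x\rangle$ by
\[
f\,\big|\begin{pmatrix}a_1&a_2\\a_3&a_4\end{pmatrix}=(a_3x+a_4)^{\kappa_0-1}\big((a_3x+a_4)^{\ell-1}\big)^sf\Big(\frac{a_1x+a_2}{a_3x+a_4}\Big).
\]
As in \cite{LWX}, let $\mathcal A_s$ be the space of $\phi:\cP\to\C_\ell\langle x\rangle$ with $\phi(\xi u)=\phi(\xi)|u$ for $u\in\Iw$. Define
\[
(U_\ell\phi)(\xi)=\sum_{j=0}^{\ell-1}\phi(\xi v_j^{-1})|v_j,\qquad v_j=\begin{pmatrix}\ell&0\\j\ell&1\end{pmatrix}.
\]
If $s\in\Z$ and $\kappa>0$, the forms with values in polynomials of degree less than $\kappa$ are the classical forms of weight $\kappa+1$.

We need a grading compatible with $G$ and with $\Pi=\left(\begin{smallmatrix}0&1\\\ell&0\end{smallmatrix}\right)$. Let $\mathbb T$ be the diagonal subgroup of $\Iw$, and $\mu$ its torsion subgroup. The stabilizer in $G\times\Iw\,\Pi^\Z$ of a point of $\cP$ projects to a finite subgroup of $\mathrm{PGL}_2(\Q_\ell)$. This subgroup embeds in $B^\times/\Q^\times$, so its order is prime to $\ell$. By the Schur--Zassenhaus theorem, each orbit of $G\times\Iw\,\Pi^\Z$ therefore contains a point whose stabilizer lies in $G\times\mathbb T\Pi^\Z$.

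The orbits of these points under $G\times\mathbb T\Pi^\Z$ form a set $\cP_1$ that meets each $\Iw$-orbit in a single $\mathbb T$-orbit. Stabilizers in $G\times\mathbb T$ are finite, so they lie in $G\times\mu$. Hence $\cP_1$ has a $G$-stable subset $\cP_0$ that meets each $\Iw$-orbit in a single $\mu$-orbit. Let $V_d$ be the module of $\mu$-equivariant functions $\cP_0\to\Z_\ell x^d$. It is a $\Z_\ell[G]$-module of rank $2(\ell+1)$ that does not depend on $s$, and $\mathcal A_s$ is the completion of $\bigoplus_dV_d\otimes\C_\ell$.

Let $\fe_0\in\Z_\ell[G]$ be the average over a Borel subgroup minus the average over $G$. We consider three idempotents $\fe$, with associated constants:
\[
(\fe,t,c_\fe)=(1,2,0),\qquad(\fe_0,\tfrac14,\tfrac c2),\qquad(1-\fe_0,\tfrac74,-\tfrac c2).
\]
The idempotent $\fe_0$ selects the Steinberg character. On $\Gamma$ this character is $3$ at $\pm1$, is $-1$ at the six elements of order $4$, and vanishes elsewhere. An element of order $4$ fixes two lines in $\F_\ell^2$ if $\ell\equiv1\pmod4$, and none otherwise. At each fixed line it acts on $x^d$ by $(-1)^{(\kappa_0-1)/2-d}$. Averaging over $\Gamma$ shows that $\fe V_d$ has rank $(\ell+1)t+2(-1)^dc_\fe$. Thus
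\begin{equation}\label{N}
N(y):=\sum_{d<y}\operatorname{rank}\fe V_d=(\ell+1)ty+c_\fe(1-(-1)^y).
\end{equation}
In the same way, the $\fe$-part of the classical forms of level $\GL_2(\Z_\ell)$ has dimension $d(\kappa)=t\kappa+O(1)$. If $\fe=1$, then $d(\kappa)=2\kappa$.

Choose a basis of each $\fe V_d$, and list all these vectors by increasing degree $d_1\le d_2\le\cdots$. Let $[n]$ again denote the first $n$. Write $\Delta_I(s)$ for the principal minor of $U_\ell$ on a finite set $I$ of basis vectors. Then
\[
\det(1-TU_\ell\mid\fe\mathcal A_s)=\sum_nc_n(s)T^n,\qquad c_n=(-1)^n\sum_{|I|=n}\Delta_I .
\]
Let $P_\fe$ be this series at $s=0$. Our goal is the following.

\begin{theorem}\label{size}
For $h\ge1$ we have $[P_{\fe_0}]_h=\frac{\ell+1}4\gamma(h)+\frac c2h+O(\sqrt h)$.
\end{theorem}

\subsection{Two properties of the minors}
For $m\ge1$, put $Q=\ell^{m-1}$ and
\[
\psi(d):=d-v(\lfloor d/Q\rfloor!),\qquad \Lambda_m(n):=\sum_{i\le n}\big(d_i-\lfloor d_i/\ell^m\rfloor\big).
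\]

\begin{lemma}\label{gauss}
Let $a\in\Z$ and $|I|=n$. As a power series in $u$, the minor $\Delta_I(a+Qu)$ has Gauss valuation at least
\[
\Lambda_m(n)+\sum_{i\in I}\psi(d_i)-\sum_{i\in[n]}\psi(d_i).
\]
\end{lemma}
\begin{proof}
Put $Z=\ell x$. Let $\mathcal D$ be the ring of formal series $\sum a_dZ^d/\lfloor d/Q\rfloor!$ with $a_d\in\Z_\ell\langle u\rangle$. If $y$ lies in the ideal $(\ell,Z^Q)$ of $\Z_\ell[[Z]]$, then $y^i/i!\in\mathcal D$ for all $i$.

The operator $U_\ell$ is a sum of actions of matrices whose first column is divisible by $\ell$. Such a matrix sends $f$ to an element of $\Z_\ell\langle u\rangle$ times $(1+a'Z)^{\kappa-1}f(w(Z))$, where $a'\in\Z_\ell$ and $w\in\Z_\ell[[Z]]$. Since $(1+a'Z)^Q\in1+(\ell,Z^Q)$, the binomial series shows that $(1+a'Z)^{\kappa-1}\in\mathcal D$.

For $d=d'+\ell d''$ with $0\le d'<\ell$, put $\omega_d=x^{d'}(x^\ell-x)^{d''}$. This is monic of degree $d$, and it transforms like $x^d$ under $\mu$. Since $(w^\ell-w)^Q\in(\ell,Z^Q)$, we have $\omega_d(w)\in\lfloor d/\ell^m\rfloor!\,\mathcal D$. Now use the $\omega_d$ as the basis of the source, and the $x^d$ as the basis of the target. An entry of $U_\ell$ in a row of degree $e$ and a column of degree $d$ then has valuation at least $\psi(e)+v(\lfloor d/\ell^m\rfloor!)$.

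The change of basis is integral, and the second term is nondecreasing in $d$. The lemma follows from the Cauchy--Binet formula and the identity $\psi(d)+v(\lfloor d/\ell^m\rfloor!)=d-\lfloor d/\ell^m\rfloor$.
\end{proof}

\begin{lemma}\label{vanish}
Suppose that $s\in\Z$, $\kappa>0$ and $|I|=n$. The order of vanishing of $\Delta_I$ at $s$ is at least each of the numbers
\begin{gather*}
n-d(\kappa)-2\#\{i\in I:2d_i\ge\kappa-1\},\\ N(\kappa)-n-d(\kappa)-2\#\{i\notin I:2d_i\le\kappa-1\}.
\end{gather*}
\end{lemma}
\begin{proof}
On classical forms put $(w\phi)(\xi)=\phi(\xi\Pi^{-1})|\Pi$. Since $\cP_1\Pi=\cP_1$, this operator maps the $\fe$-part of degree $d$ isomorphically onto that of degree $d^*:=\kappa-1-d$. The cosets $\Iw\,v_j$ and $\Iw\,\Pi$ make up $\GL_2(\Z_\ell)v_0$. So $U_\ell+w$ factors through the forms of level $\GL_2(\Z_\ell)$, and has rank at most $d(\kappa)$.

Let $I$ have $n_d$ members of degree $d$, and consider only the columns of degree less than $\kappa$. We see that the submatrix of $U_\ell$ on $I$ has corank at least
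\[
\sum_{d<\kappa}\big(n_d-\min(n_d,n_{d^*})\big)-d(\kappa).
\]
The order of vanishing is at least the corank. In each pair $\{d,d^*\}$ one member is at least $(\kappa-1)/2$, which gives the first bound. The sum is unchanged when $I$ is replaced by its complement, because degrees $d$ and $d^*$ have the same rank. In each pair one member is at most $(\kappa-1)/2$, which gives the second bound.
\end{proof}

The resulting multiplicities are described by the function
\[
\tau_D(\kappa):=\min\big((\ell+1)D-\kappa,\ \ell\kappa-(\ell+1)D\big)_+ .
\]
It is piecewise linear, with corners at $(\ell+1)D/\ell$, $2D$ and $(\ell+1)D$. Its integral is $(\ell-1)(\ell^2-1)D^2/2\ell$. For integers $u\ge1$, put $\kappa_u:=\kappa_0+(\ell-1)Qu$. This is the value of $\kappa$ at $s=Qu$.

\begin{lemma}\label{ghost}
For large real $D$, we have
\[
(\ell+1)(1-\ell^{-m})\frac{D^2}2+\sum_{u\ge1}\tau_D(\kappa_u)v(u)=(\ell+1)g(D)+O(\ell^m+\log D).
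\]
\end{lemma}
\begin{proof}
For $e\ge0$ we have
\[
\sum_{u\ge1}\tau_D(\kappa_0+(\ell-1)\ell^eu)=\frac{(\ell^2-1)D^2}{2\ell^{e+1}}+O(\ell^e).
\]
Applying this for $1\le e<m$ reduces us to the case $m=1$. Now
\[
\tau_D(\kappa)=((\ell+1)D-\kappa)_+-(\ell+1)(2D-\kappa)_++\ell\,\big(\tfrac{\ell+1}\ell D-\kappa\big)_+,
\]
and
\[
(\ell-1)\sum_{u\ge1}(y-u)_+v(u)=\frac{y^2-y}2-\fS(y)+O(1).
\]
On combining these, the linear terms cancel. With $y=\frac{\ell+1}{\ell-1}D$, the left side of the lemma becomes
\[
(\ell+1)\frac{D^2}2-\fS(y)+(\ell+1)\fS\Big(\frac{2y}{\ell+1}\Big)-\ell\,\fS\Big(\frac y\ell\Big)+O(\log D).
\]
Finally, $\ell\,\fS(y/\ell)=\fS(y)-(\ell-1)y/2+O(1)$.
\end{proof}

\subsection{An inequality for each idempotent}
\begin{proposition}\label{upper}
For large $n$, put $D=(n-c_\fe)/((\ell+1)t)$. Then
\[
v(c_n(0))\ge(\ell+1)t\,g(D)-O(\sqrt D).
\]
\end{proposition}
\begin{proof}
Choose $m$ with $\ell^m\asymp\sqrt D$. By \eqref{N},
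\[
\Lambda_m(n)=\sum_{y\ge1,\ \ell^m\nmid y}(n-N(y))_+=(\ell+1)t(1-\ell^{-m})\frac{D^2}2+O(\sqrt D).
\]
Let $|I|=n$, and let $I^*$ be the symmetric difference of $I$ and $[n]$. We have $|\psi(d)-\psi(\lfloor D\rfloor)-(d-D)|\le\frac12|d-D|+O(\log D)$. So Lemma \ref{gauss} shows that $\Delta_I(Qu)$ has Gauss valuation at least
\[
\Lambda_m(n)+\sum_{i\in I^*}\big(\tfrac12|d_i-D|-O(\log D)\big).
\]
Let $u\ge1$ be an integer with $\tau_D(\kappa_u)>0$. Use the first bound of Lemma \ref{vanish} if $\kappa_u>2D$, and the second otherwise. Then $\Delta_I(Qu)$ vanishes at $u$ to order at least $t\tau_D(\kappa_u)-2\nu(u)-O(1)$. Here $\nu(u)$ counts the $i\in I^*$ for which $(\kappa_u-1)/2$ lies between $D$ and $d_i$. Each zero at $u$ raises the valuation at $0$ by $v(u)$.

For a given $i$, the relevant $u$ form a run of $O(1+|d_i-D|/Q)$ consecutive integers of size $O(D)$. Their valuations sum to
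\begin{equation}\label{loss}
O(|d_i-D|/Q+\log D).
\end{equation}
The terms $O(1)$ cost $O(D/Q)$ in total. By Lemma \ref{ghost} we obtain
\[
v(\Delta_I(0))\ge(\ell+1)t\,g(D)-O(\sqrt D)+\sum_{i\in I^*}\big(\tfrac14|d_i-D|-O(\log D)\big).
\]
Only $O(\log D)$ terms of the last sum can be negative, so it is at least $-O(\log^2D)$.
\end{proof}

\subsection{Equality for the whole space}
Now let $\fe=1$, and put $t'=2(\ell+1)$. We use the following result of Liu, Wan, and Xiao \cite[Theorem 3.16, and Steps I and II of \S3.23]{LWX}. The coefficient $c_n$ is a power series in $\Z_\ell[[\mathsf T]]$, where $\mathsf T=\exp(\ell(\kappa-1))-1$, and it lies in the ideal $(\ell,\mathsf T)^{\Lambda_1(n)}$. Moreover, for every positive integer $D$ divisible by $\ell$, there is an $n$ with $|n-t'D|\le t'$ for which the coefficient of $\mathsf T^{\Lambda_1(n)}$ in $c_n$ is a unit.

For such an $n$, Weierstrass preparation gives points $s_1,\dots,s_{\Lambda_1(n)}\in\mathcal O$ with
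\begin{equation}\label{weier}
v(c_n(s))=\Lambda_1(n)+\sum_{j}v(s-s_j)\qquad(s\in\mathcal O).
\end{equation}

\begin{proposition}\label{lower}
Let $D=\ell^ma_0$, where $\ell\nmid a_0$ and $a_0\equiv1\pmod{\ell-1}$. Suppose that $\ell^m/\log D$ is sufficiently large, and choose $n$ as above. Then
\[
v(c_n(0))=t'g(n/t')+O(\ell^m).
\]
\end{proposition}
\begin{proof}
Write $n=t'D+j$. The function $d-\lfloor d/\ell^m\rfloor$ takes the same value at $D-1$ and at $D$, so
\begin{equation}\label{Lm}
\Lambda_m(n)=(1-\ell^{-m})\Big(\frac{t'D^2}2+jD\Big)=(1+\ell^{-1}+\dots+\ell^{1-m})\Lambda_1(n).
\end{equation}

\emph{Step 1: the Gauss valuations.} As $v(D/Q)=1$, we have $\psi(D)=\psi(D-1)$. For $y\ge0$, both $\psi(D+y)-\psi(D)$ and $\psi(D-1)-\psi(D-1-y)$ are at least $y/2$. Indeed, they equal $y$ if $y<\ell^m$, and otherwise they are $y-O(y/Q+\log(D+y))$. Let $y_i$ be the distance from $d_i$ to $\{D-1,D\}$. By Lemma \ref{gauss}, for every $a\in\Z$ the Gauss valuation of $\Delta_I(a+Qu)$ is at least
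\begin{equation}\label{gain}
\Lambda_m(n)+\frac12\sum_{i\in I^*}y_i .
\end{equation}

\emph{Step 2: the number of zeros in a disc.} By \eqref{weier}, the Gauss valuation of $c_n(a+Qu)$ is
\[
\Lambda_1(n)+\sum_{j'}\min(v(a-s_{j'}),m-1).
\]
The average of one summand over $a\bmod Q$ is at most $\ell^{-1}+\dots+\ell^{1-m}$. Equality holds only if $s_{j'}\in\Z+Q\mathcal O$. Comparing with \eqref{Lm} and \eqref{gain}, we conclude that every one of these Gauss valuations equals $\Lambda_m(n)$, and that every $s_{j'}$ lies in $\Z+Q\mathcal O$.

Let $z(a)$ be the number of $s_{j'}$ in $a+Q\mathcal O$. We have shown that the convolution on $\Z/Q\Z$ of $z$ with $\min(v(\cdot),m-1)$ is constant. The latter function is a sum of indicator functions of subgroups, including the trivial subgroup, so its Fourier coefficients are positive. Hence $z$ is constant. In particular, $c_n(Qu)$ has exactly $\Lambda_1(n)/Q$ zeros with $|u|\le1$.

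\emph{Step 3: the predicted zeros.} The three corners of $\tau_D$ are all congruent to $2Q$ modulo $(\ell-1)Q$. Since $\ell\ge5$ and $Q$ is large, every $\kappa_u$ is at distance at least $Q$ from them. Put
\[
m_u:=\min(n-2\kappa_u,\ 2\ell\kappa_u-n)_+=2\tau_{n/t'}(\kappa_u).
\]
Then $m_u=2\tau_D(\kappa_u)+j$ at the $D/Q$ points between the last two corners. We have $m_u=2\tau_D(\kappa_u)-j$ at the $D/\ell Q$ points between the first two, and $m_u=0$ elsewhere. Because the corners are congruent modulo the spacing of the $\kappa_u$, the sum of the $\tau_D(\kappa_u)$ is exactly the integral of $\tau_D$ divided by that spacing. Therefore
\[
\sum_um_u=\frac{(\ell^2-1)D^2}{\ell Q}+\frac{jD}Q\Big(1-\frac1\ell\Big)=\frac{\Lambda_1(n)}Q .
\]
So the polynomial $G(u):=\prod_{u'\ge1}(u-u')^{m_{u'}}$ has degree equal to the number of zeros found in Step 2.

\emph{Step 4: the value at $0$.} By Lemma \ref{vanish}, $\Delta_I(Qu)$ vanishes at each $u$ with $m_u>0$ to order at least $m_u-2\nu(u)$, with $\nu(u)$ as in the proof of Proposition \ref{upper}. There is now no error term. An index $i$ counted by some $\nu(u)$ has $y_i\ge Q/3$.

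Call $I$ \emph{near} if all these $\nu(u)$ vanish, and \emph{far} otherwise. By \eqref{gain}, the near minors sum to $\ell^{\Lambda_m(n)}G(u)F(u)$ with $F\in\Z_\ell\langle u\rangle$, and the far minors have Gauss valuation greater than $\Lambda_m(n)$. By Step 2, the reduction of $\ell^{-\Lambda_m(n)}c_n(Qu)$ modulo $\ell$ is a nonzero polynomial of degree $\deg G$. Hence $F$ reduces to a nonzero constant, and $F(0)$ is a unit.

If $I$ is far, then \eqref{gain} and \eqref{loss} give
\[
v(\Delta_I(0))-\Lambda_m(n)-v(G(0))\ge\sum_{i\in I^*,\ y_i\ge Q/3}\Big(\frac{y_i}2-O\Big(\frac{y_i}Q+\log D\Big)\Big)>0.
\]
Thus $v(c_n(0))=\Lambda_m(n)+\sum_um_uv(u)$. Now apply \eqref{Lm}, and Lemma \ref{ghost} at $n/t'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{size}]
We may assume that $h$ is large. Proposition \ref{upper} and \eqref{legendre} give
\begin{equation}\label{each}
[P_\fe]_h\le(\ell+1)t\,\gamma(h)+c_\fe h+O(\sqrt h)
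\end{equation}
for each $\fe$. Take $\ell^m\asymp h^{1/4}$, and take $D=h+O(\ell^m)$ as in Proposition \ref{lower}. Then \eqref{legendre} gives $[P_1]_h\ge2(\ell+1)\gamma(h)-O(\sqrt h)$. But $[P_1]_h=[P_{\fe_0}]_h+[P_{1-\fe_0}]_h$. So \eqref{each} is an equality, up to $O(\sqrt h)$, for both summands.
\end{proof}

\section{Proofs of main theorems}\label{S5}
Put $P(T):=\det(1-TU\mid\cS_k(\rho))$ and $\Phi(h):=\frac{\ell+1}4\gamma(2h)+ch$.

\begin{proposition}\label{transfer}
For $h\ge1$ we have $[P]_h=\Phi(h)+O(\sqrt h)$.
\end{proposition}
\begin{proof}
Since $U$ exchanges the two summands, we have $P(T)=P^0(T^2)$, where $P^0(T)=\det(1-TU^2\mid\cS_k^0(\rho))$. By Theorem \ref{size}, it is enough to prove that $P^0(T)P^0(-T)=P_{\fe_0}(T)P_{\fe_0}(-T)$. This amounts to
\begin{equation}\label{traces}
\Tr(U^{2b}\mid\cS_k^0(\rho))=\Tr(U_\ell^b\mid\fe_0\mathcal A_0)\qquad\text{for even }b\ge2.
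\end{equation}
We write both sides as limits of classical traces, following Koike \cite{Ko}. Put $w_j=k+(\ell-1)\ell^j$.

The basis vectors of $\cS_k^0$ of order at most $\ell^j$ span $S_{w_j}E^{-\ell^j}$. Modulo $\ell^j$ we have $E^{\ell^j}\equiv1$, and the Hecke operator $T(\ell^2)$ on $S_{w_j}$ is congruent to $U^2$. So the corresponding block of $U^2$ is congruent to the matrix of $T(\ell^2)$. By \eqref{A}, the terms of the trace that involve a vector of order greater than $\ell^j$ tend to $0$ uniformly. The left side of \eqref{traces} is therefore $\lim_j\Tr(T(\ell^2)^b\mid S_{w_j})$.

The right side is the limit of the traces at $s=2\ell^j$, where $\kappa=2w_j-2$. On the quotient by the classical forms, $U_\ell$ is divisible by $\ell^\kappa$. By the Jacquet--Langlands correspondence, the classical $\fe_0$-part of level $\GL_2(\Z_\ell)$ is the Hecke module
\[
\mathcal N_j:=S^{\rm new}_{2w_j-1}(\Gamma_0(6))\oplus S^{\rm new}_{2w_j-1}(\Gamma_0(2)).
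\]
The eigenvalues of $U_\ell$ at Iwahori level are the roots of $X^2-a_\ell X+\ell^\kappa$, for the eigenvalues $a_\ell$ of $T(\ell)$ on $\mathcal N_j$, together with numbers of valuation $(\kappa-1)/2$. The right side of \eqref{traces} is therefore $\lim_j\Tr(T(\ell)^b\mid\mathcal N_j)$.

Yang \cite[Theorems 1 and 2]{Ya} proved that, for $0<r<24$ odd and $w-r/2$ even and nonnegative, the Hecke module $\eta^rM_{w-r/2}$ is isomorphic to
\begin{gather*}
S_{2w-1}^{\rm new}\big(6,-(\tfrac8r),-(\tfrac{12}r)\big)\otimes(\tfrac{12}\cdot)\quad\text{if }3\nmid r,\\ S_{2w-1}^{\rm new}\big(2,-(\tfrac8{r/3})\big)\otimes(\tfrac{-4}\cdot)\quad\text{if }3\mid r.
\end{gather*}
The signs are Atkin--Lehner eigenvalues. As $r$ runs through the six values with $r\equiv2w\pmod4$, each choice of signs at level $6$ and at level $2$ occurs once. So the eigenvalues of $T(\ell^2)$ on $S_{w_j}$ are, up to sign, those of $T(\ell)$ on $\mathcal N_j$. This proves \eqref{traces}.
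\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Increasing $h$ slightly, we may assume that it is rational and is not a slope. Work in the orthonormal basis of $\cS_k(\rho')$. The series $R(T):=P(T)(1-TU)^{-1}$ is entire \cite{Se}. Let $F$ be a basis vector of order $j$. By Cramer's rule, each coordinate of $R(T)F$ is a convergent sum of terms $\pm T^n\det U_{I,I'}$, where $|I|=|I'|=n$ and $F\notin I$. For such an $I$, with $D=2(n-c)/(\ell+1)$, we have
\[
x(I)\ge\frac n{\ell-1}-j-O(1)\ge\frac{\ell+1}{\ell-1}h-j-O(|D-2h|+1).
\]
Apply Proposition \ref{minors} at the radius $\rho'$, with $\varepsilon=\frac\ell{\ell+1}-\rho$, and then \eqref{legendre} at $2h$. For large $n$ we get
\begin{align*}
nh-v(\det U_{I,I'})&\le ch+\tfrac{\ell+1}4\big(2hD-g(D)\big)-(\rho-\rho')x(I)+O(\log^2n)\\
&\le\Phi(h)-(\rho-\rho')\big(\tfrac{\ell+1}{\ell-1}h-j\big)+O(\sqrt h).
\end{align*}
The final bound also holds for bounded $n$, since $\Phi(h)$ grows quadratically.

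On the circle $|T|=\ell^h$ the series $P$ has no zeros, so $|P(T)|=\ell^{[P]_h}$ there. We also have $\|F\|_\rho=\ell^{(\rho-\rho')j}\|F\|_{\rho'}$. Proposition \ref{transfer} now gives, on this circle,
\begin{equation}\label{resolvent}
\|(1-TU)^{-1}f\|_{\rho'}\le\ell^{-(\rho-\rho')\frac{\ell+1}{\ell-1}h+O(\sqrt h)}\|f\|_\rho .
\end{equation}
This holds first for basis vectors, and hence for all $f\in\cS_k(\rho)$. The Laurent expansion of the resolvent on the circle is
\[
(1-TU)^{-1}=\sum_{b\ge0}T^bU^b(1-e_{\le h})-\sum_{b\ge1}T^{-b}U^{-b}e_{\le h}.
\]
Part (1) follows by applying Cauchy's inequality to \eqref{resolvent}.

For (2), the counting function is the right derivative of the convex function $[P]_h$. For $|y|\le h/2$ we have
\[
\Phi(h+y)-\Phi(h)=(\ell+1)(hy+y^2/2)+O(|y|\log h).
\]
Take $y=\pm h^{1/4}$ and use Proposition \ref{transfer}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
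The basis vectors span a dense subspace of $\cS_k(\rho)$, and they are overconvergent for every radius below $\frac\ell{\ell+1}$. By Theorem \ref{main}, their expansions converge in $\cS_k(\rho)$. This proves density. The assertion for $\rho>\frac1{\ell+1}$ is immediate from the same theorem.

If $0<\rho<\frac1{\ell+1}$, choose $f\in\cS_k^0(\rho)$ with a nonzero coefficient at an index prime to $\ell$. By Lemma \ref{trace}, $f(z)-(Uf)(\ell z)$ lies in $\cS_k^0(\rho)$. It is nonzero and is killed by $U$, so all of its components vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pr}]
Take $k=-r/2$ and $F=1$ in Lemma \ref{trace}. For every $b\ge0$ and $\rho<\frac\ell{\ell+1}$, the function $\eta^rP_\ell(r,b;z)$ lies in $\mathcal F(\rho)$, and is even or odd. Since $r$ is odd and $\ell^{b_0}>r$, the series $P_\ell(r,b_0;z)$ has only positive exponents. It therefore lies in $\cS_k(\rho)$.

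Apply Theorem \ref{main} with $\rho$ and $\rho'$ so close to the ends of the interval that $(\rho-\rho')\frac{\ell+1}{\ell-1}>1-\varepsilon$. The $q$-expansion norm is bounded by a constant times $\|\cdot\|_{\rho'}$. This gives \eqref{exact} and the error term.

Suppose that only finitely many $\lambda$ contribute. Fix $n\ge1$ with $n\equiv-r\pmod{24}$. The integers $p_r((\ell^{2b}n+r)/24)$ then satisfy a linear recurrence in $b$ over $\C_\ell$, and hence over $\Q$. This is impossible, because they grow faster than any exponential function of $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spt}]
Garvan \cite{Ga} proved that $G_\ell:=\eta(\ell z)P_\ell(\spt,1;z)$ is a weakly holomorphic form of weight $2$ on $\Gamma_0(\ell)$; see also \cite[Lemma 2.2]{BLMT}. So $\eta^{-3}P_\ell(\spt,1;z)=J\cdot G_\ell/\eta^4$ is an odd element of $\mathcal F(\rho)$ for every $\rho<\frac\ell{\ell+1}$. We have $P_\ell(\spt,b;z)=U^{b-1}P_\ell(\spt,1;z)$, and this series has only positive exponents when $b\ge3$. By Lemma \ref{trace}, it lies in $\cS_{3/2}(\rho)$. Now apply Theorem \ref{main} to $P_\ell(\spt,3;z)$, as in the preceding proof.
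\end{proof}

\end{document}
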